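\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Instability threshold for the 2-D Couette flow]{Instability threshold for the 2-D Couette flow in a finite channel in Sobolev and Gevrey spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the unforced 2-D Navier-Stokes equations near the Couette flow in a channel with non-slip walls and small viscosity $\nu$. We construct one smooth compactly supported field $u_*$ such that the boundary layer created by the perturbation $\e u_*$ is nonlinearly unstable at every amplitude $M\nu^{1/2}|\log\nu|\le\e\le\e_0$. A change of the initial data of size $e^{-c\e/\sqrt\nu}$ in $H^N$ changes the velocity by $c\e^{1/2}\nu^{1/4}$ in bounded time. We show that the transition threshold is exactly $\frac12$ in every $H^N$, $N\ge2$, and at least $\frac12(1-\frac1\sigma)$ in the Gevrey class of order $\sigma$. For $\e$ independent of $\nu$, we obtain the instability of a Prandtl layer that develops from fixed smooth data.
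\end{abstract}
\maketitle

\section{Introduction}

The plane Couette flow is linearly stable at all Reynolds numbers, yet small disturbances can destroy it when the Reynolds number is large. Following Trefethen et al. \cite{TTRD}, this sensitivity is measured by the transition threshold:

\smallskip
{\it For a norm $\|\cdot\|_X$, find the exponent $\beta(X)$ such that perturbations much smaller than $\nu^{\beta(X)}$ are stable, while larger ones need not be.}
\smallskip

We consider this problem in the channel $\Omega=\T\times(-1,1)$. The perturbation $u=v-(y,0)$ of the velocity solves
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tu-\nu\Delta u+y\pa_xu+(u^2,0)+u\cdot\nabla u+\nabla P=0,\\
&\nabla\cdot u=0,\qquad u|_{y=\pm1}=0,\qquad u|_{t=0}=u_0.
\end{aligned}\right.
\end{equation}
Let $G^\sigma$, $\sigma>1$, be the Gevrey space with norm $\sup_n n!^{-\sigma}\|\nabla^nu\|_{L^\infty}$. Without a non-slip wall, the following bounds are known.

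\smallskip
In $\T\times\R$,
\begin{itemize}
\item $\beta\le\frac13$ in Sobolev spaces \cite{MZ};
\item $\beta=0$ in $G^\sigma$ for $\sigma<2$ \cite{BMV}, and $\beta\le\frac{\sigma-2}{3(\sigma-1)}$ for $\sigma\ge2$ \cite{LMZ}.
\end{itemize}

In the channel with Navier-slip boundary condition,
\begin{itemize}
\item $\beta\le\frac13$ in $H^4$ \cite{WZ};
\item $\beta=0$ for suitable data in $G^\sigma$, $\sigma<2$ \cite{BHIW}.
\end{itemize}

For \eqref{NS}, Chen, Li, Wei and Zhang \cite{CLWZ} proved stability when $\|u_0\|_{H^2}\le c\nu^{1/2}$. The inequalities for the Fourier modes in Section 7 of their paper, summed with the weight $\langle k\rangle^{m-1}$, give in particular
\begin{equation}\label{stab}
\|\pa_x^mu\|_{L^2L^2}\le C_m\|u_0\|_X,\qquad X=H^{m+1},
\end{equation}
with $c$ depending on $m\ge1$. We take \eqref{stab} as the meaning of stability, with $m=1$ if $X$ is a Sobolev space and with each $m$ if $X$ is a Gevrey space.

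The closest work in the opposite direction is due to Bian, Grenier, Masmoudi and Zhao \cite{BGMZ}. They found that Sobolev data of size $\nu^\beta$, $\beta<\frac12$, can create a boundary layer which is itself unstable and develops a sublayer. The physical mechanism of the present paper is theirs. Their argument is computer-assisted, and later papers describe the optimality of $\frac12$ as essentially proved \cite{BHILW} or as expected \cite{HNZ,LSZ}.

Our goal is an instability theorem for the unforced equations at all amplitudes, from a logarithm above $\nu^{1/2}$ up to a constant, with an exponentially small trigger. The main obstacle is that no boundary layer is present at $t=0$. When the layer becomes unstable, the growing wave must be excited by something that was already in the initial data. In the physical literature this is called the receptivity problem.

Let $\mathcal D$ be the space of real divergence-free fields in $C_c^\infty(\Omega)$. Our main results are as follows.

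\begin{theorem}\label{thm1}
There exist $T,c>0$ and $u_*\in\mathcal D\cap\bigcap_{\sigma>1}G^\sigma$ with the following property. Suppose that either
\begin{itemize}
\item[(S)] $X=H^N$ with $N\ge2$, and $\e_X=M\nu^{1/2}|\log\nu|$ with $M=M(N)$ large, or
\item[(G)] $X=G^\sigma$ and $\e_X=\nu^\beta$ with $0<\beta<\frac12(1-\frac1\sigma)$.
\end{itemize}
There is $\e_0>0$, depending only on $N$ or on $(\sigma,\beta)$, such that for $0<\nu\le\frac12$ and $\e_X\le\e\le\e_0$ one can find $u_\sharp\in\mathcal D$ with
\[
\|u_\sharp\|_X\le e^{-c\e/\sqrt\nu},\qquad
\|\tilde u-u\|_{L^\infty([0,T]\times\Omega)}\ge c\,\e^{1/2}\nu^{1/4}.
\]
Here $u$ and $\tilde u$ solve \eqref{NS} with data $\e u_*$ and $\e u_*+u_\sharp$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $T$ be as above.

(1) For each $N\ge2$ there is $M$ such that, for any $m\ge1$, $\delta>0$ and all small $\nu$, some $u_0\in\mathcal D$ satisfies
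\[
\|u_0\|_{H^N}\le M\nu^{1/2}|\log\nu|,\qquad
\|\pa_x^mu\|_{L^2(0,T;L^2)}\ge\nu^{\frac34-\frac m2+\delta}.
\]

(2) For $\sigma>1$ and $0\le\beta<\frac12(1-\frac1\sigma)$ there is $m$ such that, for all small $\nu$, some $u_0\in\mathcal D$ satisfies
\[
\|u_0\|_{G^\sigma}\le\nu^\beta,\qquad \|\pa_x^mu\|_{L^2(0,T;L^2)}\ge\nu^{-1}.
\]
\end{theorem}

Thus one logarithm above the range of \cite{CLWZ}, the estimate \eqref{stab} with $m=1$ fails by almost the factor $\nu^{-1/4}$, and $\pa_x^2u$ is unbounded as $\nu\to0$. We conclude that
\[
\beta(H^N)=\tfrac12\quad(N\ge2),\qquad \tfrac12\big(1-\tfrac1\sigma\big)\le\beta(G^\sigma)\le\tfrac12 .
\]
For $\sigma>3$, even Gevrey regularity does not restore the exponent $\frac13$ of the slip problem. Compared with \cite{BGMZ}, the new points are the two ends of the range of amplitudes, the exponentially small trigger in the initial data with its Gevrey consequences, and a proof without numerical input.

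For $\e=\e_0$, Theorem \ref{thm1} concerns the inviscid limit. The two data have the same formal Prandtl expansion to all orders, but the solutions differ by $c\nu^{1/4}$. This is the amplitude in Grenier's theorem \cite{G}, which Grenier and Nguyen \cite{GN} raised to order one using a small force. In those works the unstable layer is built into the data. Here the perturbations converge in $H^N$ to a fixed field supported away from the walls.

The instability that we prove takes place in a bounded time interval. We do not claim that the solution fails to return to the Couette flow later.

\section{The linearized equation and key ideas of the proof}

\subsection{The linearized equation}
We translate $y$, move with the lower wall, and replace $v(t)$ by $Av(At)$. The absolute constant $A=T\ge1$ is fixed in Section 3. Now $\Omega=\T\times(0,2)$, the Couette flow is $(Ay,0)$, the viscosity is $h^2=A\nu$, and $0\le t\le1$. We absorb the factor $A$ in $u_*$ and set
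\[
R=\e/h,\qquad Y=y/h,\qquad d=\min(y,2-y),\qquad\nabla^\perp=(\pa_y,-\pa_x).
\]
The vorticity of $u$ is $\pa_yu^1-\pa_xu^2$. The number $R$ is the Reynolds number of the boundary layer.

Let $v^0$ be the solution with data $(Ay,0)+\e u_*$. The linearized equations are
\begin{equation}\label{LNS}
\pa_t\dot u-h^2\Delta\dot u+v^0\cdot\nabla\dot u+\dot u\cdot\nabla v^0+\nabla\dot P=0,\quad \nabla\cdot\dot u=0,\quad\dot u|_{\pa\Omega}=0.
\end{equation}

\begin{proposition}\label{prop:lin}
There is an absolute constant $c_1>0$ such that, under the hypotheses of Theorem \ref{thm1}, some datum $\dot u_0=\Re(e^{ik_1x}\mathbf a(y))\in\mathcal D$ satisfies $\|\dot u_0\|_X=1$ and $\|\dot u(1)\|_{L^2}\ge e^{c_1R}$.
\end{proposition}

Suppose that no choice of $M$ and $\e_0$ works. Then there is a sequence of parameters with $\e\to0$ and
\begin{equation}\label{seq}
R/|\log h|\to\infty\ \text{ in case (S)},\qquad R\gtrsim h^{-\kappa},\ \ \kappa=1-2\beta>1/\sigma\ \text{ in case (G)},
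\end{equation}
along which no single mode is amplified by $e^{c_1R}$. Summing over the modes, we get
\begin{equation}\label{contra}
\|\dot u(1)\|_{L^2}\le Ce^{c_1R}\|(1-\pa_x^2)\dot u_0\|_X\qquad\text{for all }\dot u_0\in\mathcal D.
\end{equation}
In Sections 5 and 6 we show that this is impossible.

\subsection{Key ideas and structure of the paper}
In Section 3 we choose $u_*$ so that its boundary layer is a wall jet, almost nonnegative at all times and unstable at $t=1$. In Section 4 we construct the laminar solution with an error smaller than any power of $e^{-R}$. We use the splitting of the vorticity from Maekawa's work \cite{M}.

We never follow a wave through the time at which the layer loses stability. In Section 5 we instead solve the adjoint of \eqref{LNS} backward from an unstable eigenfunction, using Ukai's change of unknown \cite{U}. We rescale at a maximum of the solution with respect to an exponential weight in complex $x$, of the kind used in \cite{Sj}. At such a point the solution is a sum of Rayleigh modes, whose growth rate we can prescribe to be small.

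The key step is in Section 6. Outside the layer, the adjoint stream function at $t=0$ is the integral of a harmonic function along particle paths. Some particles travel at the speed of the Rayleigh mode, and so they record it. By analytic continuation, \eqref{contra} makes these integrals small along slightly complex paths. Averaging over the paths through the maximum point recovers the mode and gives a contradiction.

In Section 7 we deduce nonlinear instability from tame estimates for derivatives with respect to the amplitude of the trigger. No sharp bound on the linearized evolution is needed. Section 8 contains the spectral facts.

\smallskip
Throughout, $R\ge|\log h|$, and $o(1)$ refers to the limit $\e\to0$. A quantity is \emph{negligible} if it is $O(e^{-jR})$ for every $j$. Constants do not depend on $h$ or $\e$. We fix a cutoff $0\le\chi\le1$ which equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and lies in every $G^\sigma$.

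\section{Construction of the initial data}

For $\alpha>0$ let $Jf(Y)=\int_0^Ye^{-\alpha(Y-Y')}f(Y')dY'$. This is an isomorphism from $L^2(\R_+)$ onto $H^1_0(\R_+)$ which inverts $\alpha+\pa_Y$. Its adjoint $J^*$ inverts $\alpha-\pa_Y$. For real $W$ with $W,W',W''=O(e^{-Y^2/5})$, define
\begin{gather*}
\cL_W=W+K_W,\qquad K_W=W'J+J^*W''J=J^*W'(2\alpha J-1),\\
\ell_W(f)=\int_0^\infty\sinh(\alpha Y)\,W''\,Jf\,dY .
\end{gather*}
The operator $\cL_W$ on $L^2(\R_+)$ is a form of the adjoint Rayleigh operator. It depends continuously in norm on $W\in W^{1,\infty}$. The next lemma is proved in Section 8.

\begin{lemma}\label{lem:Ray}
(1) $K_W$ is compact. The nonreal spectrum of $\cL_W$ consists of isolated eigenvalues of finite multiplicity.

(2) If $\cL_Wf=\lambda f$ with $f\ne0$ and $\Im\lambda>0$, then $\inf W\le\Re\lambda\le\sup W$ and $\ell_W(f)\neq0$.

(3) If $W=Ye^{-Y^2/4}$ and $\alpha$ is small, there is an eigenvalue with $\Im\lambda>0$.
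\end{lemma}

For $g\in C^1[0,1]$ with $g(0)=0$, let
\[
W[g](t,Y)=\int_0^tg'(t')\operatorname{erfc}\Big(\frac Y{2\sqrt{t-t'}}\Big)dt'.
\]
It solves $\pa_tW=\pa_Y^2W$ with zero initial value and boundary value $g$, and $|\pa_Y^jW[g]|\le C\|g'\|_{L^\infty}e^{-Y^2/4}$ for $j\le2$.

We now fix the constants. Take $\alpha$ from Lemma \ref{lem:Ray}(3). If $0\le g_*\in C_c^\infty(0,1)$ has integral $2\sqrt\pi$ and is supported close to $0$, then $W[g_*](1)$ is close to $Ye^{-Y^2/4}$ in $W^{1,\infty}$. Fix such a $g_*$ for which an unstable eigenvalue persists. Then there are $\eta_1,s_0,\delta_0\in(0,1)$ such that, if $\|g'-g_*'\|_{L^\infty}\le\delta_0$ and $1-s_0\le t\le1$,
\begin{equation}\label{gap}
\cL_{W[g](t)}\text{ has no spectrum on }\{\Im\lambda=\eta_1\}\text{ and has an eigenvalue above this line}.
\end{equation}
Put
\[
c_0=\alpha\eta_1s_0,\qquad c_1=c_0/8,\qquad L=\max g_*+3,\qquad A=\alpha L/c_1.
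\]
For $0<\eta\le\frac1{10}$, consider the harmonic measure of $[\eta,L]$ in the half disc $\{|\xi|<2L,\ \Im\xi>0\}$. By scaling, it is at least some $\gamma>0$, independent of $\eta$, on the rectangle
\[
\mathcal R=[-2\eta,L-1]+i[\eta/2,3\eta].
\]
We fix $\eta=\min\{\frac1{10},\frac{\eta_1}2,\frac{\gamma c_0}{16\alpha}\}$. Let $e_k(y)=\sinh k(2-y)/\sinh2k$.

\begin{lemma}\label{lem:data}
There is a complex $\psi_*\in C_c^\infty(0,2)$, lying in every $G^\sigma$, such that
$G(t)=\int_0^2e_1e^{-iAyt}(\psi_*''-\psi_*)dy$
satisfies $G(0)=0$ and $\|G'-g_*'\|_{L^\infty(0,1)}\le\min(\delta_0,\eta/2)$.
\end{lemma}

\begin{proof}
Integration by parts gives $G(t)=-At\int\psi_*e^{-iAyt}(2ie_1'+Ate_1)dy$. Since $g_*/t$ is smooth, it suffices to show that these integrals are dense in $C^1[0,1]$. Suppose that a functional $\mu$ annihilates them, and let $\hat\mu(y)=\langle\mu,e^{-iAyt}\rangle$. Then $(e_1^2\hat\mu)'=0$ on $(0,2)$. As $e_1(2)=0$, the entire function $\hat\mu$ vanishes, so $\mu=0$.
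\end{proof}

We define $u_*=\nabla^\perp\Re(e^{ix}\psi_*)$, $g=\Re G$ and $W=W[g]$. The maximum principle gives
\begin{equation}\label{range}
-\eta/2\le W\le L-3+\eta/2.
\end{equation}
Let $\cL_{W(1)}f_*=\lambda_*f_*$ with $\|f_*\|_{L^2}=1$ and $\Im\lambda_*>\eta_1$.

\section{The laminar solution}

\begin{proposition}\label{prop:base}
There is a real field $v^a=(Ay,0)+u^a$ with $\nabla\cdot u^a=0$, $u^a|_{\pa\Omega}=0$ and $u^a(0)=\e u_*$ which solves the Navier-Stokes equations up to an error whose $x$-derivatives of each order are negligible in $L^\infty L^2$. It has the following properties, for some fixed $\varrho>0$.

(a) $|\pa_x^mu^a|\le C_m\e$ and $|\pa_x^m\pa_yu^a|\le C_m(\e+Re^{-d/h})$ for all $m\ge0$.

(b) For $0\le y\le\varrho$ we have $u^a=\e u^o(t,x,y)+\e u^b(t,x,Y)$. The field $u^o$ is curl-free and holomorphic for $|\Im x|,|y|\le\varrho$. There $u^o$ and $\pa_tu^o$ are bounded, and their second components are $O(h+|y|)$. The field $u^b$ and the vorticity $\omega^b$ of $\e u^b$ are holomorphic for $|\Im x|\le\varrho$, and
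\[
|u^b|+|\pa_Yu^b|+R^{-1}|\omega^b|\le Ce^{-cY^2}\qquad(Y\ge0).
\]

(c) As $\e\to0$ and $x\to0$, we have $u^{b,1}\to W$, $\pa_Yu^{b,1}\to\pa_YW$ and $R^{-1}\omega^b\to\pa_YW$, uniformly in $(t,Y)$.
\end{proposition}

\begin{proof}
{\bf Step 1.} The approximate system.

Let $u_*$ be supported in $\{d\ge4d_0\}$. Let $\chi_1(y)$ be a cutoff supported in $\{d\ge d_0\}$ and equal to $1$ on $\{d\ge2d_0\}$. Let $\chi_2(y)$ be supported in $\{d\ge\frac34d_0\}$ and equal to $1$ on $\{d\ge d_0\}$. With $\bar k=\sqrt\e/h$, we seek the vorticity in the form
\begin{gather*}
\omega=\chi(4y/d_0)\omega^-+\chi(4(2-y)/d_0)\omega^++\e\chi_1\varpi,\\
\omega^-=R\sum_{|k|\le\bar k}w_k^-(t,Y)e^{ikx},\qquad
\omega^+=R\sum_{|k|\le\bar k}w_k^+\Big(t,\frac{2-y}h\Big)e^{ik(x-2At)}.
\end{gather*}
The velocity $u$ is given by the Dirichlet Green function for $k\ne0$, and by $(\int_0^y\omega_0,0)$ for $k=0$. On $\T\times\R$ we require
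\begin{equation}\label{int}
\pa_t\varpi+Ay\pa_x\varpi+\chi_2u\cdot\nabla\varpi=h^2\Delta\varpi,
\end{equation}
where $\varpi(0)$ is the vorticity of $u_*$. For $Y>0$ we require $w^-|_{t=0}=0$ and
\begin{equation}\label{lay}
(\pa_t-\pa_Y^2+h^2k^2)w_k^-=-N_k^-,\quad
N^-=\chi\Big(\frac y{\sqrt\e}\Big)\Big((Ay+u^1)\pa_xw^-+\frac{u^2}yY\pa_Yw^-\Big).
\end{equation}
We impose the reflected equation on $w^+$ in the frame of the upper wall.

The Neumann data vanish for $k=0$. For $k\ne0$ they are chosen so that the moments of $\omega^-_k+\omega^+_k+\e\chi_1\varpi_k$ against $e_k(y)$ and $e_k(2-y)$ stay zero, where $\omega^\pm$ are integrated over their half-lines. Integrating \eqref{lay} by parts, we see that this means
\begin{equation}\label{flux}
\pa_Yw_k^-(t,0)=\frac d{dt}\int e_k\chi_1\varpi_k\,dy+\mathcal E_k,\qquad
|\mathcal E_k|\le C\sum_\pm\big(\sqrt\e\,|w_k^\pm(t,0)|+\|e^YN_k^\pm\|_{L^1}\big),
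\end{equation}
where $\mathcal E_k$ is linear in $w_k^\pm(t,0)$ and $N_k^\pm$. The same holds for $w^+$.

\smallskip
{\bf Step 2.} Uniform bounds.

Let $\langle k\rangle w$ have the coefficients $\langle k\rangle w_k$, and set
\[
[w]=\sum_k\int_0^\infty\sup_{0\le t\le1}e^{\frac{d_0}8(2-t)|k|+\frac{Y^2}{32(1+t)}}|w_k|\,dY,\qquad
\|w\|_*=[\langle k\rangle w]+[\langle Y\rangle\pa_Yw].
\]
For $\tau=t-t'>0$ we have
\[
\frac{(Y-Y')^2}{16\tau}+\frac{Y'^2}{32(1+t')}\ge\frac{Y^2}{32(1+t)}+c\tau Y^2.
\]
Hence, after conjugation by the weight, the $j$-th derivative of the Neumann heat kernel is bounded by
\[
C\tau^{-\frac{1+j}2}\exp\big(-c(Y-Y')^2/\tau-c\tau(|k|+Y'^2)\big),\qquad j=0,1.
\]
We multiply this by $\langle k\rangle$ if $j=0$ and by $\langle Y\rangle$ if $j=1$. The integral in $(\tau,Y)$ is then bounded uniformly in $k$ and $Y'\ge0$. So a source $N$ contributes at most $C[N]$ to $\|w\|_*$. The Neumann datum acts as a point source at $Y'=0$.

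Write $\|\varpi\|_-=\|\varpi\|_{L^\infty L^2}+\|\chi_1\pa_t\varpi\|_{L^\infty H^{-2}}$. For $d\le d_0/2$, the Green function gives
\[
|u_k|\le C\e\Big(\sum_\pm\|w_k^\pm\|_{L^1}+e^{-d_0|k|/2}\|\varpi\|_-\Big).
\]
Since $\pa_yu_k^2=-iku_k^1$, the same bound with an extra factor $|k|$ holds for $|u_k^2|/d$. The Duhamel map of \eqref{lay}--\eqref{flux} therefore sends $w=(w^-,w^+)$ to a function of norm at most
\[
C\|\varpi\|_-+C\sqrt\e\,(1+\|\varpi\|_-+\|w\|_*)\|w\|_*,
\]
with the corresponding bound for differences. For bounded $\varpi$ it has a fixed point, which is Lipschitz in $\varpi$.

Now consider the set $\|\varpi\|_{L^\infty H^4}+\|\chi_1\pa_t\varpi\|_{L^\infty L^2}\le C_1$, with the given initial value and with $C_1$ large. On this set $\chi_2u=O(\e)$ in $L^\infty H^5$. By the energy estimates for \eqref{int}, solving \eqref{int} preserves the set and contracts $\|\cdot\|_-$ by a factor $C\e$. This solves the system. The usual commutator estimate then bounds $\varpi$ in every $H^m$.

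As $\e\to0$, $\varpi$ tends to $\varpi(0,x-Ayt,y)$ in $\|\cdot\|_-$. By \eqref{flux},
\begin{equation}\label{wlim}
\big\|w^--\pa_Y\Re(e^{ix}W[G])\big\|_*\to0.
\end{equation}

{\bf Step 3.} The errors.

Comparison with $Ce^{CRt+(y-4d_0)/h}$ and its reflection shows that $\varpi$ is negligible where $d\le3d_0$. By interpolation, so are its derivatives. The cutoffs in the layers cost $e^{-c\e/h^2}$, and the Fourier truncation costs $e^{-c\bar k}$. Thus $\omega$ solves the vorticity equation with a negligible error.

The slip of $u_k$ at the walls and its time derivative are $O(e^{-c/h^2})$ for $0<|k|\le\bar k$, $O(e^{-d_0|k|})$ for $|k|>\bar k$, and negligible for $k=0$. We remove the slip by subtracting from the stream function multiples of $\chi(4y/d_0)k^{-1}\sinh ky$ and of its reflection. This negligible correction gives $u^a$. The error in the velocity equation has negligible curl. Its $x$-average in the first component vanishes at $y=0$, because $\pa_Yw_0^-(t,0)=0$. It is therefore negligible up to a gradient.

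Near the lower wall the stream function of $u^a_k$ is
\[
\Big(\int_0^\infty-\int_y^\infty\Big)\frac{\sinh k(y-y')}k\,\omega_k^-(y')\,dy'.
\]
The two terms define $\e u^o$ and $\e u^b$, and $\omega^b=\omega^-$. The bound on $\|w\|_*$ gives (b) with $\varrho=d_0/32$; for $\pa_tu^o$ we insert \eqref{lay} and integrate by parts. Property (a) follows from (b), its analogue at the upper wall and the bounds on $\varpi$. Property (c) follows from \eqref{wlim}.
\end{proof}

Since $|\nabla v^a|\le CR$, the energy estimate shows that $v^0-v^a$ is negligible in $L^\infty L^2\cap L^2H^1$. By Ladyzhenskaya's inequality, solutions of \eqref{LNS} are bounded in this space by $e^{CR}\|\dot u_0\|_{L^2}$.

\section{The adjoint problem in the boundary layer}

\subsection{Reformulation of the problem}
Let $s=1-t$ and $\cT=\pa_s-v^a\cdot\nabla-h^2\Delta$. The adjoint of the linearized vorticity equation around $v^a$ can be written as
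\begin{equation}\label{adj}
\cT\Phi=q,\qquad\Delta q=\dv(\omega^a\nabla^\perp\Phi),\qquad\Phi=\pa_y\Phi=0\ \text{ on }\pa\Omega,
\end{equation}
where $\omega^a$ is the vorticity of $u^a$. We first solve a truncated version on $Y>0$. Put
\[
D=ih\pa_x,\qquad k_0=\lfloor\alpha/h\rfloor,\qquad Y_1=\sqrt R\,\min(\e^{-1/2},R^{1/4}),\qquad\chi_3=\chi(Y/Y_1).
\]
Then $\sqrt R\ll Y_1\ll R$. Let $\Pi$ be the projection on the modes $e^{-ikx}$ with $|k-k_0|\le\e^{-1/4}R$. On these modes $D=\alpha+o(1)$.

We use the unknown $f=(\pa_Y+D)\Phi$, with $\Phi|_{Y=0}=0$, and solve
\begin{equation}\label{feq}
\left\{\begin{aligned}
&(\pa_s-\pa_Y^2+D^2)f=\Pi(\pa_Y+D)(\chi_3v^a\cdot\nabla\Phi)-(D-\pa_Y)^{-1}\Pi Q,\\
&Q=h^2\dv(\omega^b\nabla^\perp\Phi)=i\pa_Y(\omega^bD\Phi)-iD(\omega^b\pa_Y\Phi),\\
&f|_{Y=0}=0,\qquad\Phi|_{s=0}=e^{-ik_0x}\phi_h(Y).
\end{aligned}\right.
\end{equation}
Here $\phi_h\in C_c^\infty(0,\sqrt R)$ tends to $Jf_*$ in $H^1$, and $\|\phi_h\|_{H^3}\le\sqrt R$.

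The function $q=(\pa_s-h^2\Delta)\Phi-\Pi(\chi_3v^a\cdot\nabla\Phi)$ satisfies $h^2\Delta q=\Pi Q$ and $q|_{Y=0}=-\pa_Yf|_{Y=0}$. Hence
\begin{align}
q&=a(s,x-iy)-\int_Y^\infty D^{-1}\sinh\big(D(Y-Y')\big)\Pi Q(Y')\,dY',\label{q}\\
a(s,x)&=-\pa_Yf|_{Y=0}-\int_0^\infty D^{-1}\sinh(DY)\Pi Q\,dY.\label{a}
\end{align}
The integral in \eqref{q} has Gaussian decay in $Y$. So $a$ describes the harmonic field outside the layer. Both $f$ and $a$ are trigonometric polynomials, and we evaluate them at complex $x=z$.

Call a function \emph{moderate} if the coefficient of $e^{-ikx}$ is $O(e^{CR-\varrho|k-k_0|/2})$. The right side of \eqref{feq} is $\Pi(\chi_3h^{-1}v^{a,2}\pa_Yf)$ plus an operator of norm $O(R)$ on $L^2$ applied to $f$. Moreover,
\begin{equation}\label{drift}
|\chi_3h^{-1}v^{a,2}|\le C\e Y_1=o(\sqrt R).
\end{equation}
By analyticity, these bounds persist with the weight $e^{\varrho|k-k_0|/2}$. The energy estimate and parabolic regularity give a solution $f$ which is moderate in $H^1_sL^2_Y\cap L^2_sH^2_Y\subset L^\infty_sH^1_Y$.

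The Dirichlet heat semigroup satisfies
\begin{equation}\label{heat}
\|\pa_Ye^{s\pa_Y^2}\|_{L^2\to L^2}\le Cs^{-1/2},\qquad\|\pa_Ye^{s\pa_Y^2}\|_{L^2\to L^\infty}\le Cs^{-3/4}.
\end{equation}
It follows that $a$ is moderate in $L^\infty_s$. For any moderate $F$,
\begin{equation}\label{mod}
e^{i\alpha z/h}F=O(e^{CR})\ \text{ and }\ e^{i\alpha z/h}(1-\Pi)F\text{ is negligible, for }|\Im z|\le\varrho/4.
\end{equation}

\subsection{Freezing the coefficients}
Let
\[
\theta_1(z)=\e^{-1/2}\big(\sqrt{1+|z|^2}-1\big),\qquad\theta(z)=\alpha\e^{-1}\Im z+\theta_1(z).
\]
For entire functions with values in $\mathbb C$ or $L^2_Y$, put $\|F\|_\cH=\sup_ze^{-R\theta(z)}\|F(z)\|$. Cauchy's estimate for $e^{i\alpha z/h}F$ on discs of radius $\sqrt\e/R$ gives
\begin{equation}\label{D}
\|(D-\alpha)F\|_\cH\le3\sqrt\e\,\|F\|_\cH.
\end{equation}
If $F$ is moderate, then $e^{-R\theta}\|\Pi F(z)\|\le\exp R(C+2\e^{-1/4}|z|-\theta_1(z))$. Hence
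\begin{equation}\label{loc}
e^{-R\theta(z)}\Pi F(z)\ \text{ is negligible for }|z|\ge\e^{1/8}.
\end{equation}
Let $\cM(s)=\sup_{s'\le s}\|f(s')\|_\cH$, so that $\cM(s)\ge\frac12$. Below, $W$ and $g$ are evaluated at $t=1-s$.

\begin{lemma}\label{lem:frozen}
We have $\|a(s)\|_\cH\le CR\cM(s)$. Uniformly for $0\le s\le1$ and $|z|\le\e^{1/8}$,
\begin{align}
\big\|\pa_sf-\pa_Y^2f+i\alpha R(\cL_W-\chi_3g)f\big\|_{L^2_Y}&=o(R)\cM(s)e^{R\theta(z)},\label{fr1}\\
|a+iR\,\ell_W(f)|&=o(R)\cM(s)e^{R\theta(z)}.\label{fr2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{mod} and \eqref{loc}, multiplying a moderate function by one of the coefficients and applying $\Pi$ increases its $\cH$ norm at most by the supremum of the coefficient, up to a negligible error. By \eqref{D} and Neumann series, we may replace $D$, $(\pa_Y+D)^{-1}$ and $(D-\pa_Y)^{-1}$ by $\alpha$, $J$ and $J^*$, with relative error $O(\sqrt\e)$. For $|z|\le\e^{1/8}$ we may then drop $\Pi$. By Proposition \ref{prop:base},
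\[
\chi_3h^{-1}v^{a,1}=R(W-\chi_3g)+o(R),
\]
while the $Y$-derivative of this function and $\omega^b$ are both $R\pa_YW+o(R)$. This proves \eqref{fr1}, except for the term $\chi_3h^{-1}v^{a,2}\pa_Yf$.

To treat that term, we apply Duhamel's formula for $\pa_s-\pa_Y^2+R$ at fixed $z$. By \eqref{drift} and \eqref{heat}, we get successively
\[
\|\pa_Yf\|_{L^2_Y}\le CR^{1/2}\cM(s)e^{R\theta},\qquad\|\pa_Yf\|_{L^\infty_Y}\le CR^{3/4}\cM(s)e^{R\theta}.
\]
The first bound and \eqref{drift} complete the proof of \eqref{fr1}. The second controls the first term of \eqref{a}. In the integral in \eqref{a} we integrate the $Y$-derivative in $Q$ by parts and expand $\sinh(DY)$ in powers of $D-\alpha$. The series converges because of the Gaussian decay of $\omega^b$. This gives \eqref{fr2}, and \eqref{loc} then gives the bound on $\|a\|_\cH$.
\end{proof}

\subsection{The solution near a weighted maximum}
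Let $b\in C^2[0,1]$ with $b(0)=0$ and $0<b'\le\eta_1$. Let $(s_h,z_h)$ maximize $e^{-R(\alpha b(s)+\theta(z))}\|f(s,z)\|_{L^2_Y}$, and put $S=\|f(s_h,z_h)\|_{L^2_Y}$. The maximum is at least $\frac12$, so $|z_h|\le\e^{1/8}$ by \eqref{loc}. Since $b$ is increasing,
\begin{equation}\label{max}
\cM(s)e^{R\theta(z_h)}\le Se^{\alpha R(b(s)-b(s_h))}\qquad(0\le s\le1).
\end{equation}

\begin{lemma}\label{lem:blow}
Every subsequence has a further subsequence along which $Rs_h\to\infty$, $s_h\to s_\infty<1$, and for every $\tau\in\R$,
\[
F_h(\tau):=S^{-1}f\Big(s_h+\frac\tau{\alpha R},z_h\Big)\rightharpoonup\sum_{j=1}^ne^{-i(\lambda_j-g_\infty)\tau}f_j\quad\text{weakly in }L^2_Y.
\]
Here $n\ge1$, and $W_\infty,g_\infty$ are the values of $W,g$ at $t=1-s_\infty$. The $f_j\ne0$ are eigenfunctions of $\cL_{W_\infty}$ with distinct eigenvalues on the line $\Im\lambda=\eta_\infty:=b'(s_\infty)$.
\end{lemma}

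\begin{proof}
We may assume that $s_h$ converges and that $\tau_h=-\alpha Rs_h\to\tau_-\in[-\infty,0]$. By \eqref{max}, $\|F_h(\tau)\|\le e^{\eta_\infty\tau}+o(1)$ locally uniformly. By \eqref{fr1}, the pairings of $F_h$ with functions in $C_c^\infty(0,\infty)$ are locally equi-Lipschitz. So a subsequence converges weakly at each $\tau$ of the limiting interval to some $F$, with
\begin{equation}\label{limit}
\pa_\tau F+i(\cL_{W_\infty}-g_\infty)F=0,\qquad\|F(\tau)\|\le e^{\eta_\infty\tau}.
\end{equation}
As $W-\chi_3g$ is real, the energy estimate for \eqref{fr1} gives, for bounded $\tau\in[\tau_h,0]$,
\begin{equation}\label{nontriv}
1\le\|F_h(\tau)\|^2+C\int_\tau^0\|K_{W_\infty}F_h\|\,d\tau'+o(1).
\end{equation}
By compactness, the integrand converges to $\|K_{W_\infty}F\|$.

Suppose that $\tau_-$ is finite. Then $s_\infty=0$, and we may assume that $F_h(\tau_h)$ converges strongly to a multiple of $f_*$. Since $\Im\lambda_*>\eta_\infty$, the bound in \eqref{limit} for $\tau\to\infty$ forces this multiple to be zero. This contradicts \eqref{nontriv}.

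So $\tau_-=-\infty$, and \eqref{nontriv} with $\tau=-1$ shows that $K_{W_\infty}F\not\equiv0$. Since $W$ vanishes at $t=0$, we have $s_\infty<1$. Thus $e^{-\eta_\infty\tau}F$ is nonzero and bounded on all of $\R$. We decompose it with the Riesz projections for the spectrum above, on and below the line $\Im\lambda=\eta_\infty$. Boundedness eliminates the first and third parts and all generalized eigenvectors.
\end{proof}

Take $b(s)=\eta_1s$. By \eqref{gap}, every limit $s_\infty$ exceeds $s_0$. Hence, for small $\e$,
\begin{equation}\label{growth}
\cM(1)\ge\tfrac12e^{c_0R}.
\end{equation}
From now on we take $b(s)=\eta(2s-s^2/2)$ and pass to a subsequence as in Lemma \ref{lem:blow}. Then $\eta\le\eta_\infty\le2\eta$ and $b''=-\eta$.

\section{The far field and linear instability}

\subsection{Duality}
Let $\Psi$ solve $\cT\Psi=a(s,x-iy)$ in $\Omega$, with zero Dirichlet data and $\Psi|_{s=0}=0$.

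\begin{lemma}\label{lem:dual}
Let $\dot u_0=\nabla^\perp\zeta$, where $\zeta$ is smooth and supported in $\{hY_1\le y\le\varrho/2\}$. Then
\[
\Big|\int_\Omega\Psi|_{s=1}\,\Delta\zeta\Big|\le h^{-1}\big(\|\dot u(1)\|_{L^2}+\|\dot u_0\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
The source is $O(e^{CR-\alpha Y/2})$. By the maximum principle, $\Psi$ has a bound of the same form. So it is negligible for $y\ge\varrho/4$.

In the strip $Y_1/4\le Y\le Y_1$, the difference $\Phi-\Psi$ vanishes at $s=0$, and $\cT(\Phi-\Psi)$ is negligible by \eqref{q} and \eqref{mod}. Let $d_1(Y)$ be the distance to the edges of the strip, and let
\[
\rho=\min\big\{1,\ \sinh(\sqrt R\,d_1)/\sinh(\sqrt R\,Y_1/4)\big\}.
\]
Then $|\rho'|\le\sqrt R\,\rho$ up to a negligible term. By \eqref{drift}, the energy estimate for $\rho(\Phi-\Psi)$ has growth rate $O(R)$. Hence $\Phi-\Psi$ is negligible in $L^2H^1$ for $Y_1/2\le Y\le3Y_1/4$.

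We glue $\Phi$ to $\Psi$ in this region and cut off $\Psi$ in $\varrho/2\le y\le\varrho$. The resulting function $\tilde\Phi$ satisfies the boundary conditions in \eqref{adj}, and
\[
\cT\tilde\Phi=q+E_1,\qquad\Delta q=\dv(\omega^a\nabla^\perp\tilde\Phi+E_2),
\]
with $E_1,E_2$ negligible in $L^2L^2$.

We test \eqref{LNS} with $\nabla^\perp\tilde\Phi$, and write $\dot\omega$ for the vorticity of $\dot u$. Up to negligible terms containing $v^0-v^a$,
\[
\frac d{dt}\int\dot\omega\,\tilde\Phi=-\int\dot\omega\,\cT\tilde\Phi+\int\omega^a\,\dot u\cdot\nabla\tilde\Phi.
\]
Since $\dot u$ vanishes on the walls and $q$ has zero mean in $x$, two integrations by parts turn $\int\dot\omega q$ into the last integral, up to the term with $E_2$. So $\int\dot\omega\tilde\Phi$ changes by a negligible multiple of $\|\dot u_0\|_{L^2}$. Finally, $\|\nabla\tilde\Phi|_{s=0}\|_{L^2}\le Ch^{-1/2}$.
\end{proof}

\subsection{Analytic continuation}
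Let $B$ be a planar Brownian motion and $B^*=\sup_{t\le1}|B_t|$. The event $\mathcal G=\{B^*\le Y_1\}$ has a complement of negligible probability. Put $v^o=(Ay,0)+\e u^o$. On $\mathcal G$, and for $p\in\mathbb C^2$ with $|p|\le\varrho':=\varrho/(16A)$, we solve
\[
P_t=p+\int_0^tv^o(t',P_{t'})dt'+\sqrt2\,hB_t,\qquad Z_t=P_t^1-iP_t^2.
\]
These paths are bounded and holomorphic in $p$. Define
\[
\Psi^o(p)=\mathbb E\,1_{\mathcal G}\int_0^1a(1-t,Z_t)\,dt.
\]
If $p=(x,y)$ is real and $y$ is comparable to $\e$, the paths stay at height $y+o(\e)$. There $v^a-v^o=O(e^{-cR^2})$. So the Feynman-Kac formula shows that $\Psi^o-\Psi|_{s=1}$ is negligible at such points. Let
\begin{equation}\label{F}
\cF=h^2\Delta_p\Psi^o=-\mathbb E\,1_{\mathcal G}\int_0^1\big[(\nabla_pZ_t\cdot\nabla_pZ_t)D^2a+ih(\Delta_pZ_t)Da\big](1-t,Z_t)\,dt.
\end{equation}
We write $p=(x,\e\xi/A)$ with $\xi$ bounded. By \eqref{mod}, $e^{i\alpha x/h}\cF=O(e^{CR})$. If $x=o(1)$, then
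\begin{equation}\label{path}
Z_t=x+\e\Big(\xi t-\frac{i\xi}A-\int_0^tg\Big)+o(\e).
\end{equation}
Let $Z_t^0$ denote the path with $B=0$, and let $t_h=1-s_h$.

\begin{lemma}\label{lem:small}
Assume \eqref{contra}. Then $S^{-1}\cF(p)\to0$ uniformly over the points $p=(x,\e\xi/A)$ with $\xi\in\mathcal R$ and $Z^0_{t_h}(p)=z_h$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Real points.

Let $\Lambda=C_2R$ and $\mathsf k(\tau)=\chi(2\tau)e^{-\Lambda\tau^2}\sin(\Lambda\tau)/(\pi\tau)$. If $F$ is holomorphic in the unit disc, then
\[
\int\mathsf kF\,d\tau=F(0)+O(\Lambda e^{-\Lambda/4}\sup|F|).
\]
To see this, split the sine into two exponentials and move the segment $[-\frac12,\frac12]$ to the upper and lower rectangular paths of height $\frac12$.

Fix a real $p_0=(x_0,y_0)$ with $|x_0|\le\varrho'/2$ and $Ay_0/\e\in[\eta,L]$. With $l=\eta\e/(2A)$, put
\[
\zeta=l^{-2}\,\mathsf k\Big(\frac{x-x_0}l\Big)\mathsf k\Big(\frac{y-y_0}l\Big).
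\]
For $C_2$ large, $\int\zeta\cF=\cF(p_0)+O(1)$. Cauchy's estimates give, for each $\sigma'>1$,
\[
|\nabla^n\zeta|\le C^{n+1}h^{-2}(h^{-1}+n^{\sigma'}\e^{-1})^n.
\]
So $\|(1-\pa_x^2)\nabla^\perp\zeta\|_X$ is at most $h^{-C}$ in case (S), and at most $\exp(Ch^{-1/\sigma}+C\e^{-1/(\sigma-\sigma')})$ in case (G). In case (G) we choose $\sigma'$ with $1-\kappa<\kappa(\sigma-\sigma')$. By \eqref{seq}, the norm is $e^{o(R)}$ in both cases. Lemma \ref{lem:dual} and \eqref{contra} now give $|\cF(p_0)|\le e^{c_1R+o(R)}$.

\smallskip
{\bf Step 2.} Complex points.

The points of the lemma have $x=z_h+O(\e)=o(1)$. Fix such an $x$ and consider
\[
H(\xi)=e^{i\alpha(x+\e\xi-i\e\xi/A)/h}\cF(x,\e\xi/A).
\]
Seen from $x$, the real diameter of the disc of radius $\varrho'/2$ has harmonic measure $1-o(1)$. Step 1 and the two-constants theorem in $x$ therefore give
\[
|H|\le e^{(c_1+\alpha L/A)R+o(R)}=e^{c_0R/4+o(R)}\quad\text{on }[\eta,L].
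\]
By \eqref{path}, $|H|=|\cF|\,e^{-\alpha\Im Z_1^0/h+o(R)}$. If $\Im\xi\ge0$, we also have $\Im Z_t\le\Im Z^0_1+o(\e)$. Lemma \ref{lem:frozen} and \eqref{F} then give $|H|\le\cM'e^{o(R)}$ in the upper half disc of radius $2L$, where $\cM'=\cM(1)e^{R\theta_1(z_h)}$.

By \eqref{growth}, $|H|\le\cM'e^{-c_0R/2}$ on $[\eta,L]$. The two-constants theorem in $\xi$ yields $|H|\le\cM'e^{-\gamma c_0R/2+o(R)}$ on $\mathcal R$. At the points of the lemma, $\Im Z^0_1\le\Im z_h+3\eta\e+o(\e)$. Using \eqref{max} with $s=1$, we obtain
\[
|\cF(p)|\le\cM(1)e^{R\theta(z_h)}e^{(3\alpha\eta-\gamma c_0/2)R+o(R)}\le Se^{(5\alpha\eta-\gamma c_0/2)R+o(R)}.
\]
The exponent is negative by the choice of $\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}
We show that the conclusion of Lemma \ref{lem:small} is false.

\smallskip
{\bf Step 1.} Paths through the maximum point.

For real $\xi\in I=[-\eta,L-2]$, we seek a path with
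\[
Z^0_{t_h}=z_h,\qquad\dot Z^0_{t_h}=\e(\xi-g_\infty+i\eta_h(\xi)).
\]
The real number $\eta_h(\xi)$ is chosen so that $\Theta(t)=\alpha b(1-t)+\theta(Z_t^0)$ has $\Theta'(t_h)=0$. This condition is linear. It makes $\eta_h$ an affine function of $\xi$, with $\eta_h\to\eta_\infty$ and $\eta_h'\to0$.

Writing $P_{t_h}=(z_h+iy,y)$, we must solve
\[
Ay/\e+(u^{o,1}-iu^{o,2})(t_h,z_h+iy,y)=\xi-g_\infty+i\eta_h(\xi).
\]
The implicit function theorem gives $Ay/\e=\xi+i\eta_\infty+o(1)$ in $C^3(I)$. Following the flow back to $t=0$, we obtain points $p(\xi)$ to which Lemma \ref{lem:small} applies.

Along these paths, Proposition \ref{prop:base}(b) gives $\dot Z^0=O(\e)$ and
\begin{gather}
\ddot Z_t^0=\e\,\pa_tu^{o,1}(t,0,0)+o(\e),\label{acc}\\
\pa_\xi Z^0_t=\e(t-t_h)(1+o(1)),\qquad\pa_\xi^jZ_t^0=O(\e|t-t_h|)\quad(j=2,3).\label{dxi}
\end{gather}
The main term in \eqref{acc} is real. Hence $\Theta''=-\alpha\eta+o(1)$, and $\Theta\le\Theta(t_h)$ on $[0,1]$. Moreover, $Z_t=Z_t^0+hn_t$, where $\pa_\xi^jn_t=O(B^*)$ for $j\le3$ and
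\[
n_t\to\bar n_t:=\sqrt2\Big(B_t^1+A\int_0^tB^2_{t'}dt'-iB_t^2\Big).
\]
By \eqref{D}, both $D$ and $D^{-1}$ are bounded on $\cH$. Lemma \ref{lem:frozen} and \eqref{max} now give
\begin{equation}\label{abound}
|(D^ja)(1-t,Z_t)|\le CRSe^{CB^*}\qquad(|j|\le2,\ 0\le t\le1,\ \xi\in I).
\end{equation}

{\bf Step 2.} Averaging over the paths.

By Lemma \ref{lem:Ray}(2) and \eqref{range}, the distinct numbers $\Re\lambda_j$ lie in the interior of $I$. Choose $\varsigma\in C_c^\infty(\operatorname{int}I)$ which equals $1$ at $\Re\lambda_1$ and $0$ at the others. We insert \eqref{F} into
\[
\mathcal I_h=S^{-1}\int\varsigma(\xi)\cF(p(\xi))\,d\xi,
\]
put $t=t_h-\tau/(\alpha R)$, and integrate first in $\xi$. If $|\tau|\ge C(1+B^*)$, then $|\pa_\xi Z_t|\ge ch|\tau|$ by \eqref{dxi}. We can then integrate by parts twice, using
\[
(D^ja)(Z_t)=\frac{ih}{\pa_\xi Z_t}\,\pa_\xi\big[(D^{j-1}a)(Z_t)\big].
\]
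Together with \eqref{abound}, this bounds the integrand of $\mathbb E\int d\tau$ by $C\langle\tau\rangle^{-2}e^{CB^*}$ for all $\tau$. So dominated convergence applies.

Fix $\tau$ and $B$, and let $t_\infty=1-s_\infty>0$. Then
\[
\frac{Z_t-z_h}h\to-\frac\tau\alpha(\xi-g_\infty+i\eta_\infty)+\bar n_{t_\infty},\qquad\nabla_pZ_t\to(1,At_\infty-i).
\]
Translation of $z$ by $hw$ is the operator $e^{-iwD}$. For bounded $w$ it equals $e^{-i\alpha w}+o(1)$ on $\cH$. Hence \eqref{fr2} and Lemma \ref{lem:blow} give
\[
\frac{(D^2a)(1-t,Z_t)}{RS}\to-i\alpha^2e^{-i\alpha\bar n_{t_\infty}}\sum_je^{i\tau(\xi-\Re\lambda_j)}\ell_{W_\infty}(f_j).
\]
By Fourier inversion,
\[
\mathcal I_h\to2\pi i\alpha\,At_\infty(At_\infty-2i)\;\mathbb E\big[e^{-i\alpha\bar n_{t_\infty}}\big]\;\ell_{W_\infty}(f_1).
\]
The expectation equals $\exp(-\frac12\alpha^2\mathbb E\,\bar n_{t_\infty}^2)\ne0$, and $\ell_{W_\infty}(f_1)\ne0$ by Lemma \ref{lem:Ray}(2). Thus the limit is nonzero. This contradicts Lemma \ref{lem:small} and proves the proposition. \qed

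\section{Nonlinear instability}

Take $k_1$ and $\mathbf a$ from Proposition \ref{prop:lin}, with $\mathbf a$ real if $k_1=0$. For $\mu\in\T^2$, let $v_\mu$ be the solution with data
\[
(Ay,0)+\e u_*+u_\sharp^\mu,\qquad u_\sharp^\mu=e^{-c_1R/2}\sin\mu_1\,\Re\big(e^{i(k_1x+\mu_2)}\mathbf a\big).
\]
Then $\|u^\mu_\sharp\|_X\le e^{-c_1R/2}$. These solutions are global and smooth in $(x,\mu)$. The difference $r=v_\mu-v^a$ solves
\begin{equation}\label{req}
\pa_tr-h^2\Delta r+v^a\cdot\nabla r+r\cdot\nabla v^a+\dv(r\otimes r)+\nabla P=E,
\end{equation}
where $E$ is negligible and independent of $\mu$. By Proposition \ref{prop:lin},
\begin{equation}\label{dmu}
\|\pa_{\mu_1}r(1)\|_{L^2(\Omega)}\ge e^{c_1R/2}\quad\text{at }\mu=0.
\end{equation}

Let $\Gamma=\big(\pa_{\mu_1},\pa_{\mu_2},R^{-1}(\pa_x-k_1\pa_{\mu_2})\big)$, and define
\[
\|r\|_n^2=\sum_{|j|\le n}\|\Gamma^jr\|^2_{L^2(\T^2\times\Omega)},\qquad r^*(t,y)=\sup_{x,\mu}|r|.
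\]
The third vector field annihilates $r(0)$, so $\|r(0)\|_n\le C_n$.

\begin{lemma}\label{lem:tame}
There is a constant $C_0$, and for each $n$ there is $b_n\in(0,1)$, with the following property. If on $[0,t_*]$
\begin{equation}\label{alt}
\|r^*\|_{L^\infty_y}\le b_nhR^{1/2}\qquad\text{or}\qquad\|r^*\|_{L^2_y}\le h^{3/2},
\end{equation}
and $\e$ is small in terms of $n$, then $\|r\|_n\le e^{C_0R}$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
We apply $\Gamma^j$ to \eqref{req} and take the inner product with $\Gamma^jr$. The term $\Gamma^jr\cdot\nabla v^a$ contributes $CR\|r\|_n^2$, with $C$ independent of $n$. For $j\ne0$, Proposition \ref{prop:base}(a) gives $\Gamma^jv^a=O(h)$ and $\nabla\Gamma^jv^a=O(1)$. So the commutators contribute $C_n(h\|\nabla r\|_n+\|r\|_n)\|r\|_n$.

For each $y$ we use Moser's product inequality in $(x,\mu)$ for the constant vector fields $\Gamma$. Its constant depends only on $n$. This gives
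\[
\|r\otimes r\|_n\le C_n\min\big\{\|r^*\|_{L^\infty_y}\|r\|_n,\ \|r^*\|_{L^2_y}\|r\|_n^{1/2}\|\pa_yr\|_n^{1/2}\big\}.
\]
The nonlinear term is at most $\|r\otimes r\|_n\|\nabla r\|_n$. After absorbing the gradients in $h^2\|\nabla r\|_n^2$, we get
\[
\frac d{dt}\|r\|_n^2\le(CR+C_n+C_nb_n^2R)\|r\|_n^2+1.
\]
It remains to take $C_nb_n^2\le1$ and $R\ge C_n$.
\end{proof}

Fix $n_0\ge3$ with $n_0>12C_0/c_1$. Then neither condition in \eqref{alt}, with $n=n_0$, can hold on all of $[0,1]$. Otherwise the Sobolev embedding in $\mu$ and interpolation would bound the left side of \eqref{dmu} by
\[
C\|r\|_3\le C\|r\|_0^{1-3/n_0}\|r\|_{n_0}^{3/n_0}\le Ce^{c_1R/4}.
\]

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $t_*\le1$ be the first time at which $\|r\|_{L^\infty}=b_{n_0}hR^{1/2}$ for some $\mu$.

While the velocity is bounded, the successive energy estimates for $u$, $\nabla u$ and $\pa_tu$, together with Stokes regularity, give $\|v_\mu\|_{H^2}\le h^{-C}$. Indeed, the right side of each estimate is integrable by the preceding one. Thus $\|r\|_{C^{1/2}}\le h^{-C}$, and
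\begin{equation}\label{interp}
\|r(t_*)\|_{L^\infty(\Omega)}\le h^{-C}\|r(t_*)\|_{L^2(\Omega)}^{1/3}\qquad\text{for every }\mu.
\end{equation}
For $\mu=0$ the right side is negligible. Hence some $\mu$ satisfies
\[
\|(v_\mu-v^0)(t_*)\|_{L^\infty}\ge\tfrac12b_{n_0}(\e h)^{1/2}.
\]
Returning to the original variables gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Hardy's inequality gives $\|r^2/d\|_{L^2}\le C\|\pa_xr^1\|_{L^2}$, and we have $dRe^{-d/h}\le\e$. By Proposition \ref{prop:base}(a), the energy estimate for \eqref{req} at fixed $\mu$ becomes
\[
\frac d{dt}\|r\|_{L^2}\le C\|r\|_{L^2}+C\e\|\pa_xr\|_{L^2}+\|E\|_{L^2}.
\]
Since $\e|k|\le1+(\e|k|)^m$, we obtain
\begin{equation}\label{high}
\sup_t\|r\|_{L^2}\le Ce^{-c_1R/2}+C\e^m\big(\|\pa_x^mv_\mu\|_{L^2L^2}+C_m\e\big).
\end{equation}

For (1), take $\e=\e_X$ in case (S), with $M$ so large that $e^{-c_1R/2}\le h^2$. Let $t_*\le1$ be the first time at which $\|r^*\|_{L^2_y}=h^{3/2}$. For every $n$, the Sobolev embedding on $\T^3$ and Lemma \ref{lem:tame} give
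\[
h^{3/2}\le CR^2\|r(t_*)\|_2\le C_nR^2\|r(t_*)\|_0^{1-2/n}e^{2C_0R/n}.
\]
Now $e^R$ is at most a fixed power of $1/h$. Taking $n$ large, we find $\mu$ with $\|r(t_*)\|_{L^2}\ge h^{3/2+\delta}$. We may assume $\delta<\frac18$. Then \eqref{high} gives $\|\pa_x^mv_\mu\|_{L^2L^2}\ge h^{3/2-m+3\delta/2}$ for small $h$. This proves (1), after enlarging $M$ to account for $\|u_*\|_{H^N}$.

For (2), choose $\beta<\beta'<\frac12(1-\frac1\sigma)$ and take $\e=\nu^{\beta'}$ in case (G). The data have $G^\sigma$ norm at most $\nu^\beta$ for small $\nu$. By \eqref{interp}, some $\mu$ has $\sup_t\|r\|_{L^2}\ge h^C$. For $m$ large, \eqref{high} gives the claim.
\end{proof}

\section{Some facts about the Rayleigh operator}

We prove Lemma \ref{lem:Ray}. The long wave instability at a maximum of the profile goes back to Cowley, Hocking and Tutty \cite{CHT}; see also \cite{GD}.

\smallskip
(1) The operator $J^*W'$ is Hilbert-Schmidt, so $K_W$ is compact. The rest follows from the analytic Fredholm theorem.

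\smallskip
(2) Let $\phi=Jf$ and $\psi=(W-\lambda)\phi$. The eigenvalue equation reads $(\alpha+\pa_Y)\psi+J^*(W''\phi)=0$. It is equivalent to each of
\begin{equation}\label{Ray}
\psi''-\alpha^2\psi=W''\phi,\qquad\big((W-\lambda)^2\phi'\big)'=\alpha^2(W-\lambda)^2\phi.
\end{equation}
We multiply the second equation by $\bar\phi$, integrate, and take the imaginary part. This gives the classical identity
\[
\int_0^\infty(W-\Re\lambda)(|\phi'|^2+\alpha^2|\phi|^2)\,dY=0,
\]
and hence the bounds on $\Re\lambda$.

The potential $W''/(W-\lambda)$ is integrable. So the nonzero decaying solution of the first equation satisfies $e^{\alpha Y}(\psi,\psi')\to\psi_\infty(1,-\alpha)$ with $\psi_\infty\ne0$. As $\psi(0)=0$, integration by parts gives $\ell_W(f)=-\alpha\psi_\infty\neq0$.

\smallskip
(3) The profile has a unique maximum $W_0$, at $Y_0=\sqrt2$, and $W''(Y_0)=-2b_0<0$. Put $\lambda=W_0+\alpha^{2/3}z$, with $z$ in a compact subset of the upper half-plane, and let $V=(W-\lambda)^2$. The second equation in \eqref{Ray} becomes
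\[
\phi'=\alpha V^{-1}\tilde\phi,\qquad\tilde\phi'=\alpha V\phi.
\]
Take the solution with $e^{\alpha Y}(\phi,\tilde\phi)\to(1,-\lambda^2)$, which is holomorphic in $z$. On $[3,\infty)$ the coefficients differ from their limits by $O(\alpha e^{-Y^2/5})$. Hence $(\phi,\tilde\phi)(3)=(1,-\lambda^2)+O(\alpha)$.

On $[0,3]$ we have $|V|\ge c(\alpha^{2/3}+|Y-Y_0|^2)^2$, so $\alpha\int_0^3|V|^{-1}\le C$. Thus the solution is bounded there, and $\tilde\phi=-\lambda^2+O(\alpha)$. With $Y=Y_0+\alpha^{1/3}\tau$, we find as $\alpha\to0$ that
\[
\phi(0)\to1+W_0^2\int_\R\frac{d\tau}{(z+b_0\tau^2)^2}=1+\frac{\pi W_0^2}{2\sqrt{b_0}}\,z^{-3/2},
\]
locally uniformly in $z$. The limit has a zero with $\arg z=2\pi/3$. By Hurwitz's theorem, $\phi(0)$ has a nearby zero for small $\alpha$. For this $z$, the function $f=\phi'+\alpha\phi$ is the required eigenfunction. \qed

\begin{thebibliography}{99}
\bibitem{BHILW} J. Bedrossian, S. He, S. Iyer, L. Li and F. Wang, {\it Stability threshold of close-to-Couette shear flows with no-slip boundary conditions in 2D}, arXiv:2510.16378.
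\bibitem{BHIW} J. Bedrossian, S. He, S. Iyer and F. Wang, {\it Uniform inviscid damping and inviscid limit of the 2D Navier-Stokes equation with Navier boundary conditions}, arXiv:2405.19249.
\bibitem{BMV} J. Bedrossian, N. Masmoudi and V. Vicol, {\it Enhanced dissipation and inviscid damping in the inviscid limit of the Navier-Stokes equations near the two dimensional Couette flow}, Arch. Ration. Mech. Anal. 219 (2016).
\bibitem{BGMZ} D. Bian, E. Grenier, N. Masmoudi and W. Zhao, {\it Boundary driven instabilities of Couette flows}, Comm. Math. Phys. (2025), arXiv:2409.00307.
\bibitem{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, {\it Transition threshold for the 2-D Couette flow in a finite channel}, Arch. Ration. Mech. Anal. 238 (2020).
\bibitem{CHT} S. J. Cowley, L. M. Hocking and O. R. Tutty, {\it The stability of solutions of the classical unsteady boundary-layer equation}, Phys. Fluids 28 (1985).
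\bibitem{GD} D. G\'erard-Varet and E. Dormy, {\it On the ill-posedness of the Prandtl equation}, J. Amer. Math. Soc. 23 (2010).
\bibitem{G} E. Grenier, {\it On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GN} E. Grenier and T. Nguyen, {\it $L^\infty$ instability of Prandtl layers}, Ann. PDE 5 (2019).
\bibitem{HNZ} S. He, B. Niu and W. Zhao, {\it Couette flow with Robin boundary condition (I): the viscosity-independent friction}, arXiv:2607.17468.
\bibitem{LMZ} H. Li, N. Masmoudi and W. Zhao, {\it Asymptotic stability of two-dimensional Couette flow in a viscous fluid}, arXiv:2208.14898.
\bibitem{LSZ} Z. Li, S. Shen and Z. Zhang, {\it Asymptotic stability threshold of the 2-D monotone shear flow with no-slip boundary condition}, arXiv:2603.01797.
\bibitem{M} Y. Maekawa, {\it On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane}, Comm. Pure Appl. Math. 67 (2014).
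\bibitem{MZ} N. Masmoudi and W. Zhao, {\it Stability threshold of two-dimensional Couette flow in Sobolev spaces}, Ann. Inst. H. Poincar\'e C 39 (2022).
\bibitem{Sj} J. Sj\"ostrand, {\it Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).
\bibitem{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy and T. A. Driscoll, {\it Hydrodynamic stability without eigenvalues}, Science 261 (1993).
\bibitem{U} S. Ukai, {\it A solution formula for the Stokes equation in $\R^n_+$}, Comm. Pure Appl. Math. 40 (1987).
\bibitem{WZ} D. Wei and Z. Zhang, {\it Asymptotic stability threshold of the 2D Couette flow in a finite channel}, Ann. Inst. H. Poincar\'e C 43 (2026), 501--540.
\end{thebibliography}
\end{document}
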